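\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\dens}{dens}

\title[Spectral gaps without spectral decimation]{Spectral gaps on polygaskets and nested fractals without spectral decimation}
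\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Laplacian on every polygasket, including the pentagasket, has gaps in its spectrum, and that its rescaled eigenvalues accumulate only on a set of measure zero. The same holds on every fully symmetric post-critically finite fractal other than an interval. We also obtain gaps for the Lindstr{\o}m snowflake and for all convex nested fractals based on an odd polygon, a square, a simplex or a cross-polytope. The proofs rest on a general lower bound for the density of the gaps in terms of the spectral dimension. Finally, we prove a conjecture of Kr\"on and Teufl, and show that a conjecture of Hare, Steinhurst, Teplyaev and Zhou is true for post-critically finite fractals and false in general.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The spectrum of a Laplacian is said to have \emph{gaps} if its eigenvalues satisfy $\limsup\lambda_{i+1}/\lambda_i>1$. Weyl's law rules this out on a compact manifold, but it does happen on fractals. There it forces oscillations in the eigenvalue asymptotics of \cite{KL93} and, together with heat kernel bounds, gives uniform convergence of Fourier series along a subsequence \cite{Str05}. It is therefore natural to ask which fractals have gaps.

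The known answers come from spectral decimation, which describes the spectrum by iterating a rational function $R(z)$ of one variable. This was done for the Sierpinski gasket in \cite{FS92}, and criteria covering further examples were given in \cite{Zho10}. Hare, Steinhurst, Teplyaev and Zhou \cite{HSTZ} showed that a fully symmetric fractal has gaps exactly when the Julia set of $R$ is totally disconnected, and conjectured that the only exceptions are Chebyshev polynomials. Kr\"on and Teufl \cite{KT04} made a related conjecture for self-similar graphs; see \cite{KM24} for recent evidence. Our starting point is the theorem of Kelleher, Gupta, Margenot, Marsh, Oakley and Teplyaev \cite{KGM14}, who computed $R$ for the $3N$-gaskets and deduced gaps from the position of its poles. Their method needs the number of cells to be divisible by three. For the pentagasket there is numerical evidence of gaps \cite{ASST}, and this example is singled out in \cite[Section~3]{HSTZ} as lying beyond spectral decimation.

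In this paper we obtain gaps without computing any eigenvalue. We study a function $g(z)$, the scaling limit of the resolvent kernel at a boundary point. Almost every energy at which $g$ is real lies in a gap. Self-similarity determines the mean of $\arg g$ in terms of the spectral dimension. On the other hand, a corner cell is attached to the rest of the fractal at only a few points, and this forces $\arg g$ to be large wherever $g$ is not real. Comparing these facts produces gaps. For polygaskets and fully symmetric fractals, a study of the case of equality shows that the gaps have full measure.

Two of our tools come from earlier work. The renormalization of boundary matrices, as a rational map in several variables, was developed by Sabot \cite{Sab03}. The lower bound for $\arg g$ adapts the value distribution argument of Breimesser and Pearson \cite{BP00}, which underlies Remling's theorem \cite{Rem11} that right limits of a Jacobi matrix are reflectionless on the essential support of its absolutely continuous spectrum. We prove the version that we need.

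\section{Definitions and main results}\label{results}

Let $K=\bigcup_{i=1}^M F_i(K)$ be a connected post-critically finite (p.c.f.) self-similar set with boundary $V_0$, $|V_0|\ge2$. For a word $w$ of length $n$ we call $F_w(K)$ an $n$-cell, and we put $V_n=\bigcup_{|w|=n}F_w(V_0)$. Two points of $V_n$ are adjacent if they lie in a common $n$-cell. Distinct $n$-cells meet only in the images of $V_0$.

Let $(\E,\F)$, $\F\subset C(K)$, be the energy of a regular harmonic structure with equal weights, so that
\[
\E(u,v)=\rho\sum_{i=1}^M\E(u\circ F_i,v\circ F_i),\qquad \rho>1 .
\]
Let $\mu$ give mass $M^{-n}$ to each $n$-cell. On $L^2(\mu)$, the form $\E$ with domain $\F$ or $\F_0=\{u\in\F:u|_{V_0}=0\}$ defines the nonnegative Neumann or Dirichlet Laplacian. Their spectra $\sigma_N$, $\sigma_D$ are discrete, and $0\notin\sigma_D$. These facts can be found in \cite{Kig01}. We write $\cN_N$, $\cN_D$ for the eigenvalue counting functions, and
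\[
c=M\rho,\qquad d_s=\frac{2\log M}{\log c}
\]
for the scaling factor of the Laplacian and the spectral dimension. We assume the following.
\begin{enumerate}
\item[(A1)] Each point of $V_0$ lies in exactly one cell $F_i(K)$, and is the fixed point of $F_i$.
\item[(A2)] A group $\G$ of homeomorphisms of $K$ preserves $\E$ and $V_0$, and is transitive on $V_0$. For each $\gamma\in\G$ and each $i$ there are $\gamma'\in\G$ and $j$ with $\gamma\circ F_i=F_j\circ\gamma'$.
\end{enumerate}
Fix $p\in V_0$ and label the maps so that $F_1(p)=p$. The corner cell $F_1(K)$ is attached to the other cells along $F_1(Q)$, where
\[
Q=\{q\in V_0: F_1(q)\in F_i(K)\text{ for some }i\ne1\}\subset V_0\setminus\{p\}.
\]
The subgroup $\G_1\subset\G$ of elements commuting with $F_1$ fixes $p$ and preserves $Q$. We let
\[
k=\text{the number of orbits of $\G_1$ in $Q$}.
\]
We say that $K$ is an \emph{interval} if $|V_0|=2$ and the graph $V_1$ is a path. In that case the Laplacian is a multiple of $-d^2/dx^2$ on $[0,1]$, and there are no gaps.

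The \emph{limit spectrum} $\Sigma$ is the set of all $x>0$ of the form $\lim_i c^{-n_i}x_i$, where $n_i\to\infty$ and $x_i\in\sigma_N\cup\sigma_D$. It is closed in $(0,\infty)$ and $c\Sigma=\Sigma$. If $[\alpha,\beta]$ misses $\Sigma$, then $[c^n\alpha,c^n\beta]$ contains no eigenvalue for large $n$, so $\limsup\lambda_{i+1}/\lambda_i\ge\beta/\alpha$ for both boundary conditions. We measure sets $A$ with $cA=A$ by their logarithmic density
\[
\dens A=\frac1{\log c}\int_{A\cap[1,c]}\frac{dx}x\in[0,1].
\]

\begin{thm}\label{general}
Under \textup{(A1)} and \textup{(A2)},
\[
\dens\Sigma\le k(2-d_s).
\]
In particular, the Dirichlet and Neumann spectra have gaps if $d_s>2-1/k$. If $k=1$, they have gaps if and only if $K$ is not an interval.
\end{thm}

Equality holds for an interval. The theorem is proved in Subsection~\ref{s-general}.

Our main examples are the \emph{ring gaskets} $K_{N,j}$, where $N\ge3$ and $1\le j<N/2$. Such a gasket has maps $F_i$ with fixed points $v_i$, $i\in\Z/N\Z$, and is the quotient of the shift space defined by the relations
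\[
F_i(v_{i+j})=F_{i+1}(v_{i+1-j})
\]
and their images under all $F_w$. The $3N$-gasket of \cite{KGM14} is $K_{3N,N}$. The regular polygasket with $N$ sides, $4\nmid N$, is $K_{N,\lceil N/4\rceil}$, and the pentagasket is $K_{5,2}$. The group $\G$ is dihedral. Taking $p=v_0$ gives $Q=\{v_j,v_{-j}\}$, so $k=1$.

\begin{rmk}
The energy on $K_{N,j}$ is that of \cite{BCF07}. If $r$ is the rotation $v_i\mapsto v_{i+1}$, the maps $r^i\circ F_0$ generate the same set, with boundary $\{v_0,v_j,v_{-j}\}$. By the $\Delta$--Y transform, a star with resistances $(s_1,s_2,s_2)$ renormalizes by
\[
(s_1,s_2)\mapsto\bigl(s_1+2j^2s_2/N,\ s_1+2j(N-2j)s_2/N\bigr).
\]
The Perron eigenvalue is $\rho>1$, and the eigenvector defines a reflection invariant energy. Its self-similarity makes it invariant under $r$, and hence self-similar for $F_i=r^i\circ F_0\circ r^{-i}$ as well.
\end{rmk}

Following \cite{HSTZ}, we call $K$ \emph{fully symmetric} if $\G$ is doubly transitive on $V_0$ and conjugation by $\G$ permutes the maps $F_i$. Then $Q=V_0\setminus\{p\}$, and again $k=1$. All the p.c.f.\ fractals of \cite{HSTZ} satisfy (A1) and (A2).

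\begin{thm}\label{null}
Let $K$ be a ring gasket, or a fully symmetric p.c.f.\ fractal other than an interval. Then $\Sigma$ has Lebesgue measure zero. In particular, for both boundary conditions,
\[
\limsup_{i\to\infty}\lambda_{i+1}/\lambda_i>1.
\]
Moreover, there is an open set $\cO\subset(0,\infty)$ of full measure with the following property. For $\cN=\cN_N$ or $\cN_D$ there are locally constant functions $A,B$ on $\cO$ such that, for each $x\in\cO$ and all sufficiently large $n$,
\begin{equation}\label{exact}
\cN(c^nx)=A(x)M^n+B(x).
\end{equation}
\end{thm}

The proof is in Subsection~\ref{s-null}. For the Sierpinski gasket, \eqref{exact} is due to Strichartz \cite{Str12}.

Next let $P$ be a regular polygon, or a regular simplex or cross-polytope of dimension at least three. Let $F_i(x)=rx+t_i$, $0<r<1$, be distinct maps with $F_i(P)\subset P$. Suppose that the symmetries of $P$ permute the sets $F_i(P)$, that their union is connected and contains the vertices of $P$, and that any two of them meet in at most a common vertex. We call the attractor a \emph{convex nested fractal} based on $P$. It is nested in the sense of \cite{Lin90}, with $V_0$ the vertex set of $P$. It therefore carries a symmetric regular harmonic structure with equal weights (see \cite{Lin90} and \cite[Section~3.8]{Kig01}), and (A1) and (A2) hold. The Lindstr{\o}m snowflake is the example with seven hexagons and $r=1/3$.

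\begin{thm}\label{nested}
The Dirichlet and Neumann spectra of a convex nested fractal have gaps, except possibly when all three of the following hold: $P$ is a polygon with an even number $N\ge6$ of sides, a corner cell meets three other cells, and $d_s\le3/2$. The Lindstr{\o}m snowflake has $d_s>3/2$, so it has gaps.
\end{thm}

This is proved in Subsection~\ref{s-nested}.

\begin{rmk}
One would like to know that every nested fractal other than an interval has gaps. We do not prove this. Our method gives no conclusion when $k\ge2$ and $d_s\le2-1/k$.
\end{rmk}

Our last result concerns spectral decimation itself. By a \emph{cell graph} we mean a connected graph that is an edge-disjoint union of $M$ complete graphs on $\beta\ge2$ vertices, with a boundary of $\beta$ pairwise nonadjacent vertices. We require the automorphisms preserving the boundary to be doubly transitive on it. The cell graph has \emph{bounded geometry} if each boundary vertex lies in only one of the complete graphs; otherwise degrees grow without bound under repeated substitution. Let $\Delta_0$ and $\Delta_1$ be the probabilistic Laplacians of the complete graph and of the cell graph. The decimation function $R$ is defined by writing the Schur complement of $\Delta_1-z$ onto the boundary as $\phi(z)(\Delta_0-R(z))$.

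\begin{thm}\label{julia}
\begin{enumerate}[(i)]
\item For a cell graph of bounded geometry, the Julia set of $R$ is an interval if and only if the graph is a path.
\item There is a fully symmetric finitely ramified fractal in the sense of \cite{HSTZ}, not p.c.f., with a regular harmonic structure of equal weights, whose spectrum has no gaps and whose function $R$ is not conjugate to a polynomial.
\end{enumerate}
\end{thm}

Part (i) is the conjecture of Kr\"on and Teufl recalled in the introduction of \cite{KM24}, stated in terms of the cell graph. Part (ii) disproves \cite[Conjecture~1]{HSTZ}, while Theorem~\ref{general} confirms that conjecture in the p.c.f.\ case. Both parts are proved in Section~\ref{decimation}.

\section{Energy, boundary matrices and the counting function}\label{energy}

Put $\Omega=\C\setminus[0,\infty)$ and $\HH=\{z:\im z>0\}$, and let $\E_z(u,v)=\E(u,v)-z\int uv\,d\mu$, extended bilinearly to complex functions. If $z\notin\sigma_D$, each $f\in\C^{V_0}$ has a unique extension $u_f$ such that $\E_z(u_f,v)=0$ for all $v\in\F_0$. The Dirichlet-to-Neumann matrix $\Lambda(z)$ is the symmetric matrix defined by
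\[
h^T\Lambda(z)f=\E_z(u_f,v)\qquad\text{whenever } v|_{V_0}=h.
\]
It is meromorphic in $z$ and commutes with the action of $\G$ on $V_0$. Taking $v=\overline{u_f}$ shows that $\Lambda(z)>0$ for $z<0$ and $\im\Lambda(z)<0$ for $z\in\HH$. Here $\im L=(L-L^*)/2i$, and inequalities are in the sense of forms.

For a symmetric matrix $L$ on $V_0$, define a symmetric matrix $L^{(m)}$ on $V_m$ by
\[
u^TL^{(m)}u=\sum_{|w|=m}(u\circ F_w)^TL\,(u\circ F_w).
\]
Let $T_m(L)$ be its Schur complement onto $V_0$, and write $T=T_1$, so that $T_m=T^m$. For $L\ge0$ the form $T_m(L)$ is the minimum of $L^{(m)}$ over extensions, so $T_m$ is monotone. The matrix $E=\Lambda(0)$ satisfies $T(E)=E/\rho$.

\begin{lem}\label{decomp}
\begin{enumerate}[(i)]
\item If $z\in\Omega$, then $\Lambda(c^mz)=\rho^mT_m(\Lambda(z))$.
\item Suppose that $x>0$, $x\notin\sigma_D$, and $\Lambda(x)$ is definite. Then $c^mx\notin\sigma_N\cup\sigma_D$ for all $m\ge0$. If $\Lambda(x)>0$, then
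\[
\cN_N(c^mx)=\cN_D(c^mx)=M^m\cN_D(x).
\]
If $\Lambda(x)<0$, then
\[
\cN_N(c^mx)=\cN_D(c^mx)+|V_0|=M^m\cN_D(x)+|V_m|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Self-similarity gives $\E_{c^mz}(u,v)=\rho^m\sum_{|w|=m}\E_z(u\circ F_w,v\circ F_w)$. For $z\notin\sigma_D$, split $\F$ into the functions vanishing on $V_m$ and the functions $u$ for which every $u\circ F_w$ is of the form $u_f$. This splitting is orthogonal for $\E_{c^mz}$. Up to the factor $\rho^m$, the form on the first summand is a direct sum of $M^m$ copies of $\E_z|_{\F_0}$, and the form on the second is $\Lambda(z)^{(m)}$. The space $\F_0$ splits in the same way, with $\Lambda(z)^{(m)}$ restricted to $V_m\setminus V_0$.

In both (i) and (ii), all principal submatrices of $\Lambda^{(m)}$ are invertible. Eliminating the values on $V_m\setminus V_0$ gives (i). In (ii) the forms are nondegenerate, and counting their negative directions gives the formulas.
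\end{proof}

Define the open set
\[
\cO=\{x>0:\text{ for some $n\ge0$, $c^nx\notin\sigma_D$ and $\Lambda(c^nx)$ is definite}\}.
\]
The same $n$ works on a neighborhood of $x$, so Lemma~\ref{decomp} gives
\begin{equation}\label{disjoint}
\cO\cap\Sigma=\varnothing .
\end{equation}
Since $|V_{m+1}|-M|V_m|$ is independent of $m$, the lemma also proves \eqref{exact} on $\cO$. Our task is to show that $\cO$ is large.

\begin{lem}\label{chain}
If $K$ is not an interval, then $\rho<M$, that is, $d_s>1$.
\end{lem}

\begin{proof}
Let $q,q'\in V_0$ have the largest effective resistance, say $r_0$, in the network $E$. In the network $E^{(1)}$ their resistance is $\rho r_0$, while two points of one cell have resistance at most $r_0$. If a shortest chain of $1$-cells from $q$ to $q'$ has $l$ cells, the triangle inequality gives $\rho\le l\le M$.

If $\rho=M$, this chain uses every cell. The intersection graph of the cells is then a path, with the cell of $q$ at one end. By transitivity, every cell containing a boundary point is an end. Distinct boundary points lie in distinct cells, so $|V_0|=2$ and $V_1$ is a path.
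\end{proof}

Let $\cS$ be the class of holomorphic functions $H$ on $\Omega$, with values in the symmetric matrices of some fixed size, such that $H$ is real and positive definite on $(-\infty,0)$ and $\im H\ge0$ on $\HH$. We use two standard properties of this class.

First, $H(z)$ is invertible. Indeed, if $H(z)v=0$ with $z\in\HH$, the open mapping theorem forces $v^*Hv\equiv0$, so $v=0$. Both $H$ and $-H^{-1}$ have nonnegative imaginary part. Hence the nontangential boundary value $H(x)$ from $\HH$ exists and is invertible for almost every $x\in\R$.

Second, for real $v\ne0$ the function $v^THv$ omits $(-\infty,0]$. By Montel's theorem, a sequence in $\cS$ that stays between two positive definite matrices at $z=-1$ has a subsequence converging locally uniformly to an element of $\cS$. Consequently, convergence on $(-\infty,0)$ to a positive definite limit implies convergence on $\Omega$.

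We now set
\[
L_n(z)=\rho^{-n}\Lambda(c^nz),\qquad G_n(z)=L_n(z)^{-1}.
\]
Then $G_n\in\cS$ and $L_{n+m}=T_m(L_n)$. Each $G_n$ is meromorphic on $\C$, and real on $\R$ away from its poles.

\begin{prop}\label{limit}
There is a scalar function $g\in\cS$ such that $G_n(z)\to g(z)I$ on $\Omega$. It satisfies $g(cz)=g(z)/\rho$.
\end{prop}

\begin{proof}
It suffices to prove convergence for $z<0$. If $0<sI\le L\le s'I$, then $sI\le T(L)\le s'I$. For the lower bound, discard the terms at interior vertices. For the upper bound, extend by zero and use (A1). Thus the smallest eigenvalue of $L_n(z)$ increases to a finite positive limit. It remains to show that the off-diagonal entries tend to zero.

By the Markov property, the off-diagonal entries of $\Lambda(z)$ are nonpositive. By transitivity, its diagonal entries have a common value $\ell$, and its row sums have a common positive value $\ell(1-\kappa)$, where $0\le\kappa<1$. Hence
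\[
\Lambda(z)^{(n)}=\ell\,\deg_n\,(I-P_n),
\]
where the diagonal matrix $\deg_n$ counts the $n$-cells at each vertex. The matrix $P_n$ has nonnegative entries, is supported on adjacent pairs, and has row sums $\kappa$.

Let $u$ equal the indicator of $q$ on $V_0$ and satisfy $u=P_nu$ on $V_n\setminus V_0$. Then $|u|\le1$, and induction gives $|u(y)|\le\kappa^{d_n(y,q)}$, where $d_n$ is the graph distance. For $q'\in V_0\setminus\{q\}$ we obtain
\[
|L_n(z)_{q'q}|=\ell\,|(P_nu)(q')|\le\ell\kappa^{d_n(q',q)}.
\]
This tends to zero because the diameters of the $n$-cells do. The functional equation follows from $G_n(cz)=G_{n+1}(z)/\rho$.
\end{proof}

\section{Computation of the phase of $g(z)$}\label{phase}

For $x>0$ we write $g(x)$ for the boundary value, with $\arg g(x)\in[0,\pi]$, and we put
\[
Z=\{x>0:\im g(x)>0\}.
\]
Then $cZ=Z$. We shall repeatedly use the following principle (compare \cite[Theorem~2.1]{Rem11}).
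\begin{enumerate}
\item[(W)] If uniformly bounded harmonic functions $u_n$ converge pointwise on $\HH$ to $u$, then their boundary values converge weak-$*$ in $L^\infty(\R)$. We write $u_n\wto u$.
\end{enumerate}
It holds because the Poisson kernels span a dense subspace of $L^1(\R)$. We also use the Cayley transform $C(w)=(w-i)/(w+i)$, which satisfies $C(-\bar w)=\overline{C(w)}$.

\subsection{Real boundary values and the mean phase}

\begin{lem}\label{real}
Almost every point of $(0,\infty)\setminus Z$ belongs to $\cO$.
\end{lem}

\begin{proof}
Let $A\subset(0,\infty)\setminus Z$ be bounded and measurable. For a real unit vector $v$, (W) gives $C(v^TG_nv)\wto C(g)$. On $A$ all these functions have modulus one, so the convergence holds in $L^2(A)$. Apply this to finitely many $v$ and use polarization. Along a subsequence, $G_n(x)\to g(x)I$ for almost every $x\in A$. Since $g(x)$ is real, finite and nonzero almost everywhere on $A$, some $G_n(x)$ is definite. It remains to discard the countable set $\bigcup_nc^{-n}\sigma_D$.
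\end{proof}

\begin{lem}\label{mean}
We have
\[
\frac1{\log c}\int_1^c\arg g(x)\,\frac{dx}x=\pi\,\frac{\log\rho}{\log c}=\frac\pi2(2-d_s).
\]
\end{lem}

\begin{proof}
For $0<t\le\pi$ let $J(t)=\int_1^c\log g(re^{it})\,dr/r$. Since $\log g$ is holomorphic,
\[
J'(t)=i\bigl(\log g(ce^{it})-\log g(e^{it})\bigr)=-i\log\rho .
\]
As $J(\pi)$ is real, $\im J(t)=(\pi-t)\log\rho$. Let $t\to0$ and use bounded convergence.
\end{proof}

\subsection{Cutting off a corner}

Let $W\cong\C^k$ be the space of $\G_1$-invariant functions on $V_0$ that vanish outside $Q$. We use the normalized indicators of the orbits as its basis. Write the compression of $G_n$ to $\C e_p\oplus W$ as
\[
\widetilde G_n=\begin{pmatrix}a_n&b_n^T\\ b_n&D_n\end{pmatrix}.
\]
For $q\in Q$, let $\nu(q)\ge1$ be the number of $i\ne1$ with $F_1(q)\in F_i(K)$. It is constant on orbits, and we regard $\nu$ as a diagonal matrix on $W$.

\begin{lem}\label{cut}
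There are $k\times k$ matrix functions $H_n\in\cS$ such that $H_n\to g\,\nu^{-1}$ on $\Omega$ and
\begin{equation}\label{schur}
g=a_n-b_n^T(D_n+H_n)^{-1}b_n .
\end{equation}
\end{lem}

\begin{proof}
Fix $n$ and $m\ge1$. Let $Y$ be the part of $L_n^{(m)}$ contributed by the cells other than $F_1^m(K)$, regarded as a matrix on the vertices of those cells. By (A1), $F_1(K)\cap V_0=\{p\}$. Therefore those cells meet $F_1^m(K)$ exactly in $F_1^m(Q)$, and $\nu(q)$ of them contain $F_1^m(q)$. Identify $F_1^m(Q)$ with $Q$, and let $H_{n,m}\in\cS$ be the compression of $Y^{-1}$ to $W$.

Solve $L_n^{(m)}u=e_p$. Then $u$ is $\G_1$-invariant, and $u(p)=a_{n+m}$ because $L_{n+m}=T_m(L_n)$. The current $J=Yu$ is supported on $F_1^m(Q)$, so it lies in $W$. On the corner cell, $u\circ F_1^m=G_n(e_p-J)$. Computing $u$ on $F_1^m(Q)$ from both sides gives $b_n-D_nJ=H_{n,m}J$. Hence
\begin{equation}\label{finite}
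a_{n+m}=a_n-b_n^T(D_n+H_{n,m})^{-1}b_n .
\end{equation}

For $z<0$, let $s_n$ and $s_n'$ be the smallest and largest eigenvalues of $G_n(z)$. Comparing each summand of $Y$ with a multiple of the identity gives
\[
s_n\nu^{-1}\le H_{n,m}(z)\le s_n'\nu^{-1}.
\]
So, as $m\to\infty$, a subsequence of $H_{n,m}$ converges to some $H_n\in\cS$ with the same bounds. Now \eqref{finite} gives \eqref{schur}. Since $s_n,s_n'\to g(z)$, we also get $H_n\to g\,\nu^{-1}$.
\end{proof}

\subsection{A lower bound for the phase}

For an invertible $k\times k$ matrix $H$ with $\im H\ge0$, let $\Arg H\in[0,k\pi]$ be the sum of the arguments of its eigenvalues, each taken in $[0,\pi]$. This is a continuous branch of $\arg\det H$. We have
\begin{equation}\label{Arg}
\Arg H\ge\arg(v^*Hv)\qquad\text{whenever }v^*Hv\ne0 .
\end{equation}
To see this, we may assume by continuity that $\im H>0$, and by a unitary change of basis that $v=e_1$. Then $\det H=H_{11}\det H'$, where the Schur complement $H'$ also has $\im H'>0$. The function $\Arg H-\arg H_{11}-\Arg H'$ is continuous on the convex set $\{\im H>0\}$, takes values in $2\pi\Z$, and vanishes at $iI$. So it vanishes identically, and \eqref{Arg} follows.

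\begin{prop}\label{lower}
For almost every $x\in Z$ we have $\arg g(x)\ge\pi/(2k)$. If $k=1$, equality holds almost everywhere on $Z$.
\end{prop}

\begin{proof}
For $\zeta\in\HH$ put
\[
X_n(z,\zeta)=D_n(z)-\frac{b_n(z)b_n(z)^T}{a_n(z)+\zeta}.
\]
This is a Schur complement of $\widetilde G_n+\zeta e_pe_p^T$, so $\im X_n>0$ for $z\in\HH$. For real $z$ outside a countable set, $\widetilde G_n$ is real and $\det D_n\ne0$. At such points $\im X_n\ge0$ and
\[
\det X_n=\frac{\det\widetilde G_n+\zeta\det D_n}{a_n+\zeta}\ne0 .
\]
For fixed $\zeta$ we have $X_n(z,\zeta)\to g(z)I$ on $\HH$, so (W) gives $\Arg X_n(\cdot,\zeta)\wto k\arg g$.

The functions $\zeta\mapsto\Arg X_n(x,\zeta)$ are harmonic with values in $[0,k\pi]$. They are therefore equicontinuous on compact subsets of $\HH$, uniformly in $n$ and $x$. By approximation with simple functions, we may thus let $\zeta$ depend measurably on $x$. We take $\zeta=-\overline{g(x)}$, and write $X_n(x)=X_n(x,-\overline{g(x)})$ for $x\in Z$. By Lemma~\ref{cut} and (W), also $\Arg H_n\wto k\arg g$. Hence, for every bounded measurable $A\subset Z$,
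\begin{equation}\label{weak}
\int_A(\Arg H_n+\Arg X_n)\,dx\longrightarrow2k\int_A\arg g\,dx .
\end{equation}

Since $D_n+H_n\in\cS$, identity \eqref{schur} holds for the boundary values at almost every $x\in Z$. There $a_n$, $b_n$ and $D_n$ are real. Put $v=(D_n+H_n)^{-1}b_n$, so that $b_n^Tv=a_n-g$. Then
\begin{equation}\label{reflect}
H_nv=b_n-D_nv=-\overline{X_n}\,v .
\end{equation}
The number $w=v^*H_nv=a_n-\bar g-v^*D_nv$ has imaginary part $\im g>0$. By \eqref{reflect}, $\bar v^{\,*}X_n\bar v=-\bar w$. So \eqref{Arg} gives
\[
\Arg H_n+\Arg X_n\ge\arg w+\arg(-\bar w)=\pi,
\]
with equality if $k=1$. Insert this in \eqref{weak}. As $A$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The case of one orbit}

When $k=1$, the functions $a_n,b_n,D_n$ are scalars, and a set $Z$ of positive measure imposes algebraic relations on their limits.

\begin{prop}\label{rigid}
Suppose that $k=1$ and $Z$ has positive measure. Then there is $\eta>0$ with the following property. For every $a\in\R$ there is a sequence of pairs $(n,x)$, with $x>0$ not a pole of $G_n$ or $G_{n+1}$, along which
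\begin{equation}\label{relations}
a_n(x)\to a,\qquad D_n(x)\to a,\qquad b_n(x)^2\to a^2+\eta^2,\qquad
\frac{b_{n+1}(x)^2}{a_{n+1}(x)^2+\eta^2}\to1 .
\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{lower}, $-\bar g=g$ almost everywhere on $Z$. So $X_n(x)$ is the boundary value on $Z$ of the holomorphic map $\widehat X_n(z)=X_n(z,g(z))$ from $\HH$ to $\HH$, and $\widehat X_n\to g$. By \eqref{reflect}, $C(\widehat X_n)=\overline{C(H_n)}$ on $Z$. By (W), the weak limits of the two sides are the real functions $C(g)$ and $C(g/\nu)$, so $\nu=1$. Applying (W) to a product of bounded holomorphic functions, we get
\[
|C(H_n)|^2=C(H_n)\,C(\widehat X_n)\wto C(g)^2=|C(g)|^2\qquad\text{on }Z.
\]
Thus $C(H_n)\to C(g)$ in $L^2(Z\cap[1,c])$, and $H_n\to g$ in measure on that set.

Choose $\eta>0$ such that $Z_\eps=\{x\in Z\cap[1,c]:|g(x)-i\eta|<\eps\}$ has positive measure for every $\eps>0$. Let $\chi(w)$ be the harmonic measure of $(a-\eps,a+\eps)$ seen from $w\in\HH$. Applying (W) to $\chi\circ a_n$ gives
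\[
\bigl|\{x\in Z_\eps:|a_n(x)-a|<\eps\}\bigr|\longrightarrow\int_{Z_\eps}\chi(g(x))\,dx>0 .
\]
For large $n$ there is therefore a subset of $Z_\eps$ of positive measure on which $|a_n-a|$, $|H_n-g|$ and $|H_{n+1}-g|$ are all less than $\eps$.

At almost every such point, \eqref{schur} reads $(a_n-g)(D_n+H_n)=b_n^2$, with $g$ purely imaginary. Its real and imaginary parts give
\[
D_n=\frac{\im H_n}{\im g}\,a_n-\re H_n,\qquad
b_n^2=\frac{\im H_n}{\im g}\,\bigl(a_n^2+|g|^2\bigr),
\]
and the same formulas hold for $n+1$. Let $\eps\to0$.
\end{proof}

\section{Gaps in the spectrum}\label{gaps}

\subsection{The density bound}\label{s-general}

\begin{proof}[Proof of Theorem~\ref{general}]
By Lemma~\ref{real} and \eqref{disjoint}, almost every point of $\Sigma$ lies in $Z$. Proposition~\ref{lower} and Lemma~\ref{mean} give
\[
\frac\pi{2k}\dens Z\le\frac\pi2(2-d_s).
\]
Hence $\dens\Sigma\le k(2-d_s)$. If this is less than one, the closed set $\Sigma$ misses an interval, and there are gaps. The last assertion follows from Lemma~\ref{chain}.
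\end{proof}

\subsection{Gaps of full measure}\label{s-null}

\begin{proof}[Proof of Theorem~\ref{null}]
By Lemma~\ref{real} and the discussion around \eqref{disjoint}, it suffices to show that $Z$ has measure zero. Suppose not, and let $\eta$ be given by Proposition~\ref{rigid}.

\emph{Ring gaskets.} Put $y=G_n(v_0,v_{\pm j})$ and $\xi=G_n(v_j,v_{-j})$. Then $b_n^2=2y^2$ and $D_n=a_n+\xi$. The matrix $G_{n+1}$ is circulant, and we compute its eigenvalues.

Let $\omega^N=1$, and solve $L_n^{(1)}u=\sum_l\omega^le_{v_l}$. By rotation symmetry, the current from cell $l$ to cell $l+1$ is $J\omega^l$ for some $J$. Cell $0$ thus receives the currents $1$, $-J$, $J\bar\omega$ at the images of $v_0$, $v_j$, $v_{-j}$. Continuity at $F_0(v_j)=F_1(v_{1-j})$ reads
\[
y-a_nJ+\xi J\bar\omega=\omega\,(y-\xi J+a_nJ\bar\omega).
\]
The eigenvalue of $G_{n+1}$ on $(\omega^l)_l$ is therefore
\begin{equation}\label{ring}
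u(v_0)=a_n-yJ(1-\bar\omega)=a_n-\frac{y^2(1-\re\omega)}{a_n-\xi\re\omega}.
\end{equation}
This is an identity of meromorphic functions of $z$.

Apply \eqref{relations} with $a=1$, and put $t=(1+\eta^2)/2$. Then $\xi\to0$ and $y^2\to t$, so \eqref{ring} tends to $1-t+t\re\omega$. Thus the diagonal entries of $G_{n+1}$ tend to $1-t$, the entries at $(v_l,v_{l\pm1})$ tend to $t/2$, and all other entries tend to zero. Consequently
\[
\lim b_{n+1}^2\le t^2/2,\qquad \lim\,(a_{n+1}^2+\eta^2)=(1-t)^2+2t-1=t^2 .
\]
This contradicts the last relation in \eqref{relations}.

\emph{Fully symmetric fractals with $|V_0|\ge3$.} All off-diagonal entries of $G_n$ have one value $y$. Hence $D_n-a_n=(|V_0|-2)y$ and $b_n^2=(|V_0|-1)y^2$. By \eqref{relations}, the first quantity tends to zero and the second does not. This is impossible.

\emph{Fully symmetric fractals with $|V_0|=2$.} Here $\det G_n=a_n^2-b_n^2$. Since $G_{n+1}=T(G_n^{-1})^{-1}$, the pair $(a_{n+1},b_{n+1})$ is obtained from $(a_n,b_n)$ by a fixed rational map, homogeneous of degree one. So
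\[
\det G_{n+1}/\det G_n=\Phi(a_n/b_n)
\]
for a fixed rational function $\Phi$. For all but finitely many $a$, the rational map is regular at both points $(a,\pm\sqrt{a^2+\eta^2})$. For such $a$, both determinants tend to $-\eta^2$ along the sequence in \eqref{relations}. Thus $\Phi=1$ at one of the points $\pm a/\sqrt{a^2+\eta^2}$.

It follows that $\Phi\equiv1$, and so $\det\Lambda(cz)=\rho^2\det\Lambda(z)$. The function $\det\Lambda$ is holomorphic near $0$ and vanishes there to some finite order $l\ge1$. Therefore $\rho^2=c^l\ge M\rho$. By Lemma~\ref{chain}, $K$ is an interval, contrary to assumption.
\end{proof}

\subsection{Convex nested fractals}\label{s-nested}

\begin{lem}\label{contacts}
A convex nested fractal has $k\le2$. If $k=2$, then $P$ is a polygon with an even number $N\ge6$ of sides, and the corner cell meets three other cells.
\end{lem}

\begin{proof}
Here $\G_1$ is the stabilizer of $p$ in the symmetry group of $P$. For a simplex it is transitive on $V_0\setminus\{p\}$, so $k=1$. In general put $P_1=F_1(P)$. Every other $F_i(P)$ is a translate $P_1+\tau$ with $p+\tau\in P$.

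Let $P$ be the unit ball of $\ell^1$, with $p=e_1$. The set $P_1\cap(P_1+\tau)$ is symmetric about the midpoint of the two centers. If it is a single vertex, then $\tau=\pm2re_i$ for some $i$, and $p+\tau\in P$ forces $\tau=-2re_1$. So $|Q|=1$.

Now let $P$ be an $N$-gon. The set $B=P_1-P_1$ is a regular $2l$-gon centered at $0$, where $l=N/2$ for even $N$ and $l=N$ for odd $N$. Normalize its circumradius to one. Two translates of $P_1$ have overlapping interiors if the translation between them lies in the interior of $B$. If it lies in the relative interior of an edge of $B$, then they share a segment ($N$ even), or a vertex of one lies inside an edge of the other ($N$ odd). So the neighbors of $P_1$ correspond to vertices $\tau$ of $B$.

Suppose that two such vertices make an angle less than $\pi/3$. This angle is a multiple of $\pi/l$, so it is at most $\pi/3-2\delta$, where $\delta=\pi/(6l)\le\pi/12$. Their distance is then at most
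\[
2\sin(\pi/6-\delta)=\cos\delta-\sqrt3\sin\delta<\cos\delta-2\sin2\delta\sin\delta=\cos3\delta .
\]
Since $\cos3\delta$ is the inradius of $B$, the two neighbors would overlap.

The directions of the neighbors are thus at least $\pi/3$ apart. They lie in a cone of angle $\pi-2\pi/N$, so there are at most three neighbors, and at most two if $N\le4$. Each neighbor accounts for one point of $Q$. Finally, $Q$ is invariant under the reflection fixing $p$. This reflection fixes no other vertex if $N$ is odd, and only the opposite vertex if $N$ is even. Hence $Q$ is one orbit if $|Q|\le2$. If $|Q|=3$, then $N$ is even and there are two orbits.
\end{proof}

\begin{lem}\label{snow}
For the Lindstr{\o}m snowflake, $\rho\le1.9$.
\end{lem}

\begin{proof}
Let $A$ be the circulant matrix on $V_0=\Z/6\Z$ that kills constants and has eigenvalue $1/\alpha_m$ on $(e^{i\pi mq/3})_q$, where
\[
(\alpha_1,\dots,\alpha_5)=(12,9,8,9,12).
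\]
The dual form on vectors of sum zero is
\[
A^{\#}(f)=\frac16\sum_{m=1}^5\alpha_m|\hat f(m)|^2,\qquad \hat f(m)=\sum_qf(q)e^{-i\pi mq/3}.
\]
The matrix $T(A)$ is also real, symmetric and circulant. Write its nonzero eigenvalues as $1/\alpha_m'$. We bound them by Thomson's principle: if currents $f_i$ of sum zero on the seven cells add up to a current $f$ supported on $V_0$, then $T(A)^{\#}(f)\le\sum_iA^{\#}(f_i)$.

The outer cells form the ring $F_q(v_{q+2})=F_{q+1}(v_{q-1})$, and the central cell $F_*(K)$ is attached by $F_q(v_{q+3})=F_*(v_q)$. For $l=1,2,3$ and $s\in\R$, put $\omega=e^{i\pi l/3}$, $\psi=\pi(l-3)/6$, $\tau=(1-s)/(2\cos\psi)$, and
\[
f_0=(1,\ 0,\ -\tau e^{i\psi},\ -s,\ -\tau e^{-i\psi},\ 0).
\]
Give outer cell $q$ the current $\omega^qf_0(\cdot-q)$, and give the central cell the current $(s\omega^q)_q$. Each has sum zero. Since $e^{2i\psi}=-\omega$, they add up to $(\omega^q)_q$ on $V_0$. Hence $\alpha_l'\le A^{\#}(f_0)+\alpha_ls^2$. Using $\hat f_0(m)=1-(-1)^ms-2\tau\cos(\psi-2\pi m/3)$, we obtain:
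\[
\begin{array}{c|c|c|c|c}
l&s&\hat f_0(1),\dots,\hat f_0(5)&\text{bound for }\alpha_l'&1.9\,\alpha_l\\ \hline
1&1/2&5/2,\ 0,\ 1,\ 3/2,\ 1&22.21&22.8\\
2&1/4&2,\ 3/4,\ 1/2,\ 3/2,\ 5/4&16.24&17.1\\
3&1/5&8/5,\ 6/5,\ 2/5,\ 6/5,\ 8/5&15.10&15.2
\end{array}
\]
Thus $T(A)\ge A/1.9$. Choose $t$ with $A\le tE$. Then $1.9^{-n}A\le T^n(A)\le t\rho^{-n}E$ for all $n$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nested}]
Since $|V_0|\ge3$, $K$ is not an interval. Theorem~\ref{general} gives gaps if $k=1$, and also if $k=2$ and $d_s>3/2$. Now apply Lemma~\ref{contacts}. The inequality $d_s>3/2$ is equivalent to $\rho^3<M$, and for the snowflake $\rho^3\le6.859<7$ by Lemma~\ref{snow}.
\end{proof}

\section{Spectral decimation and Julia sets}\label{decimation}

Consider a cell graph, and let $\theta=\beta/(\beta-1)$ be the nonzero eigenvalue of $\Delta_0$. The Schur complement $\phi(\Delta_0-R)$ has eigenvalue $S_0=-\phi R$ on constants, and $S_1=\phi(\theta-R)$ on their orthogonal complement. Thus
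\begin{equation}\label{R}
R=\frac{\theta S_0}{S_0-S_1}.
\end{equation}
The rational functions $-S_0$ and $-S_1$ map $\HH$ into $\HH$. So the zeros and poles of $S_0$ and $S_1$ are real and simple, and each function decreases between its poles. Both are positive for $z<0$ and negative for $z>\theta$, since the spectrum of $\Delta_1$ lies in $[0,\theta]$. At infinity, $S_0\sim S_1\sim-z$ and $S_0-S_1=O(1/z)$.

Hence $\deg R\ge2$, and $\infty$ is an attracting fixed point of $R$. Also, $R(z)\in[0,\theta]$ exactly when $S_0/S_1\in[-\infty,0]$. The complement of $[0,\theta]$ is therefore forward invariant. By Montel's theorem it lies in the basin of $\infty$, and the Julia set $\mathcal J$ lies in $[0,\theta]$.

\subsection{Bounded geometry}

\begin{proof}[Proof of Theorem~\ref{julia}\textup{(i)}]
For a path, $1-R$ is a Chebyshev polynomial in $1-z$, and $\mathcal J=[0,2]$.

Conversely, bounded geometry means that the Schur complement equals $T(\Delta_0-z)$, with $T$ defined as in Section~\ref{energy}. Define $\rho\ge1$ by $T(\Delta_0)=\Delta_0/\rho$. Then
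\[
S_0(z)=-Mz+O(z^2),\qquad S_1(0)=\theta/\rho,
\]
so $0$ is a repelling fixed point of $R$. Suppose that $\mathcal J=[0,a]$.

We first show that $a=\theta$. The interior vertices form a connected graph, so the least Dirichlet eigenvalue $z_1$ of $\Delta_1$ is simple, with a positive symmetric eigenfunction. It is thus a pole of $S_0$ and not of $S_1$, and $R(z_1)=\theta$. On $(0,z_1)$ both functions are finite and $S_0<0$, so $R$ has no zero there. But $0$ is a simple zero of $R$ and $\deg R\ge2$, so $R$ has another zero, which lies in $\mathcal J$. Hence $z_1\le a$, and $\theta=R(z_1)\in\mathcal J$.

Now $R$ preserves $[0,\theta]$, so $S_0$ and $S_1$ have opposite signs on $(0,\theta)$ apart from finitely many points. In that interval, the zeros of each function must therefore be exactly the poles of the other. So $S_0S_1$ has no finite zeros or poles except at $0$ and $\theta$. Its behavior at $0$ and $\infty$ then gives
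\[
S_0(z)S_1(z)=z(z-\theta).
\]
Comparing derivatives at $0$ yields $\rho=M$. The proof of Lemma~\ref{chain} uses only the first level network, and it shows that the graph is a path.
\end{proof}

\subsection{An example without gaps}

\begin{proof}[Proof of Theorem~\ref{julia}\textup{(ii)}]
Join a vertex $p$ to $u_1,\dots,u_4$. Join $v_1$ to $u_1,u_2$, join $v_2$ to $u_3,u_4$, and join $w$ to $v_1,v_2$. Take a second, primed, copy of this graph. Add a vertex $o$ joined to $w,w'$. For $i=1,2$ add a vertex $s_i$ joined to $v_i$, to $v_i'$, and to a new leaf $t_i$. This is a cell graph with $28$ edges and boundary $\{p,p'\}$.

Let $\gamma$ be an involution of the graph that exchanges the two copies, sends $v_1$ to $v_2'$, and exchanges $s_1$ and $s_2$. It preserves no edge. We may therefore orient the edges so that $(x,x^*)$ is positively oriented exactly when $(\gamma x^*,\gamma x)$ is, and so that all edges at $p$ point away from $p$. Repeatedly replace each oriented edge by a copy of the graph, and complete in the rescaled graph metric. This gives a finitely ramified fractal on which $\gamma$ induces an isometry that permutes the contractions by conjugation. Each boundary point is fixed by the contraction of every cell containing it. So the fractal is fully symmetric in the sense of \cite[Definition~1]{HSTZ}. The resistance between $p$ and $p'$ in the cell graph is $\frac12+\frac34+\frac12>1$, so the harmonic structure is regular.

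Put $y=1-z$. The equation $\Delta_1f=zf$ at the interior vertices has the following solutions, even and odd under the exchange of primed and unprimed vertices:
\[
\begin{array}{c|cccccc}
&o,\,t_i&s_i&w&v_i&u_i&p\\ \hline
\text{even}&2&2y&2y&3y^2-1&6y^3-4y&P_0=12y^4-11y^2+1\\
\text{odd}&0&0&2&3y&6y^2-1&P_1=12y^3-5y
\end{array}
\]
The corresponding eigenvalue of the Schur complement is $y-f(u_1)/f(p)$. This gives
\[
S_0=(y^2-1)P_1/P_0,\qquad S_1=P_0/P_1.
\]
Since $P_0^2+(1-y^2)P_1^2=1+3y^2$, formula \eqref{R} yields
\[
R=\frac{2(1-y^2)P_1^2}{1+3y^2},\qquad 2-R=\frac{2P_0^2}{1+3y^2}.
\]
So $R$ maps $[0,2]$ into itself. The complement of $[0,2]$ is then exactly the basin of $\infty$, and $\mathcal J=[0,2]$. By \cite[Theorem~2]{HSTZ}, a fully symmetric finitely ramified fractal with a regular harmonic structure of equal weights has gaps if and only if $\mathcal J$ is totally disconnected. Hence this fractal has no gaps.

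A rational map of degree at least two that is conjugate to a polynomial has an attracting fixed point with no other preimage. The only attracting fixed point of $R$ is $\infty$, and $R$ has poles at $y=\pm i/\sqrt3$. So $R$ is not conjugate to a polynomial.
\end{proof}

\end{document}
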